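# Finiteness of Ramanujan complexes beyond type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple $p$-adic group of rank at least two, whose absolute type is not $A_n$, $B_3$, $D_4$, $D_5$ or $E_6$. We prove that, up to conjugacy, only finitely many lattices in $G$ give Ramanujan quotients of its building. All other lattices exceed the Ramanujan bound by a uniform amount. In particular, the Riemann Hypothesis of Fang, Li and Wang for zeta functions of complexes from $\mathrm{Sp}_4(F)$ holds for only finitely many complexes.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field of order $q$. Let $G$ be the group of $F$-points of an adjoint absolutely simple $F$-group, and let $K\subset G$ be a compact open subgroup. "Type" always means absolute type.

Every lattice $\Gamma\subset G$ is cocompact. We call $\Gamma$ **$K$-Ramanujan** if every irreducible constituent of $L^2(\Gamma\backslash G)$ with a nonzero $K$-fixed vector is one-dimensional or tempered. For $K$ hyperspecial this is the definition of a Ramanujan complex in [LSV, FLW]. For $K$ an Iwahori subgroup it is the stronger definition used in [EGG, DMZ].

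### Previous results

Infinite families of Ramanujan complexes, generalizing the graphs of [LPS], were constructed for $\mathrm{PGL}_n$ in positive characteristic by Li [Li] and Lubotzky–Samuels–Vishne [LSV]. First [Fi] treated inner forms. Evra–Parzanchevski [EP] and Dalal–Mínguez–Zou [DMZ] used unitary groups over number fields, the latter in all ranks and conditionally on the endoscopic classification. All these groups have type $A$.

The authors of [LSV] expressed the hope of constructing Ramanujan complexes for other simple groups. Fang, Li and Wang [FLW] took up the first case, $\mathrm{PGSp}_4$, and showed that the Ramanujan property is equivalent to a Riemann Hypothesis for their zeta function. No infinite family has been found for any group outside type $A$. Evra, Gerbelli-Gauthier and Gustafsson [EGG] record this problem. For $\mathrm{SO}_5$ they conditionally prove a weaker density property, and they construct some non-Ramanujan quotients.

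Nontempered automorphic representations have long been known [HPS, BLS]. They show that *some* congruence subgroups of certain arithmetic groups are not Ramanujan. This also happens in type $A$ [LSV], so it does not decide whether a good choice of number fields, global forms and levels gives an infinite family.

### New results

**Theorem A.** *Suppose that $G$ has $F$-rank at least $2$ and that its type is not $A_n$, $B_3$, $D_4$, $D_5$ or $E_6$. Then, for every $K$, there are only finitely many conjugacy classes of $K$-Ramanujan lattices in $G$.*

The theorem covers $\mathrm{PGSp}_{2n}(F)$ for all $n\ge2$, and all groups of type $G_2,F_4,E_7,E_8$. In absolute rank at least $7$, it says that infinite families can occur only in type $A$.

The failure is uniform. For $a\in G$ put $\deg a=|KaK/K|$, and let $T_a$ be the operator that averages a right $K$-invariant function over $KaK/K$. Let $\nu_a(\Gamma)$ be its norm on the orthogonal complement of the characters in $L^2(\Gamma\backslash G)^K$. If $\Gamma$ is $K$-Ramanujan, Harish-Chandra's estimate gives
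$$\nu_a(\Gamma)\le\|T_a\|_{L^2(G/K)}\ll_\epsilon(\deg a)^{-1/2+\epsilon}.\tag{1}$$

**Theorem B.** *Under the same hypotheses there are $a\in G$ with $\deg a^j\to\infty$, a constant $c>0$, and an explicit $\beta>\frac12$ (Table 1) with the following property. For each $j\ge1$, all but finitely many conjugacy classes of lattices satisfy*
$$\nu_{a^j}(\Gamma)\ge c\,(\deg a^j)^{\beta-1}.$$

Theorem A follows from Theorem B and (1) by fixing a large $j$.

For $\mathrm{PGSp}_4$ we locate an offending zero exactly. Let $A_1,A_2$ be the vertex operators of [FLW], and put
$$\Pi(u)=I-A_1u+qA_2u^2-q^3A_1u^3+q^6u^4I.$$
Their Riemann Hypothesis says that all nontrivial zeros of $\det\Pi(u)$ have absolute value $q^{-3/2}$. A zero is nontrivial if it comes from an infinite-dimensional representation.

**Theorem C.** *For all but finitely many conjugacy classes of lattices in $\mathrm{PGSp}_4(F)$, the polynomial $\det\Pi(u)$ has a nontrivial zero at $u=q^{-2}$.*

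Exceptions do occur. For odd $p$, the group $\mathrm{SO}_5(\mathbb Z[1/p])$ of the sum of five squares is transitive on special vertices, because that form has class number one. It is therefore Ramanujan for hyperspecial $K$. We do not determine the exceptions, and we do not settle the types $B_3,D_4,D_5,E_6$; see Remark 6.4.

### Method

We find subgroups $H$ for which $L^2(G/H)$ is not tempered, and show that almost every $\Gamma\backslash G$ contains an $H$-orbit meeting only a small part of $\Gamma\backslash G/K$. Passing from such an orbit to an eigenvalue is a finite version of an idea of Burger, Li and Sarnak [BLS]. The inequality $\beta>\frac12$ is the analogue of the Benoist–Kobayashi criterion [BK].

The main work is to find small orbits in all but finitely many lattices. Sections 4 and 5 do this by volume estimates in the spirit of Borel–Prasad [BP], up to subgroups of finitely many lattices. Section 6 treats those subgroups. No classification of automorphic representations is used.

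From now on $G$ is as in Theorem A. Implied constants depend only on $G$ and $K$, except in the proof of Proposition 6.3.

## 2. Test spaces

### 2.1 Arithmetic preliminaries

By Margulis's arithmeticity theorem [Ma, Ch. IX], a lattice $\Gamma\subset G$ comes from the following data:

- a totally real field $k$, of degree $d$ and discriminant $D$, with a place $v_0$ such that $k_{v_0}=F$;
- a simply connected absolutely almost simple $k$-group $\mathbf G$, compact at all real places, with adjoint group $\bar{\mathbf G}$;
- an identification $\bar{\mathbf G}(k_{v_0})=G$, under which $\Gamma$ is a $\{v_0\}$-arithmetic subgroup of $\bar{\mathbf G}(k)$.

Let $\mathbb A'$ be the ring of adeles away from $\infty$ and $v_0$. The group $\Gamma$ is finitely generated and relatively compact in $\bar{\mathbf G}(\mathbb A')$. By strong approximation, $\mathbf G(k)$ is dense in $\mathbf G(\mathbb A')$. Let $G^+$ be the image of $\mathbf G(F)$ in $G$; it has finite index. Let $\tilde K\subset\mathbf G(F)$ be the preimage of $K$.

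We use the following known facts.

**(a)** A simply connected semisimple $k$-group has trivial $H^1$ at finite places, satisfies the Hasse principle, and has Tamagawa number $1$ [PR, Chs. 5–6].

**(b)** A homogeneous space of such a group, with connected semisimple geometric stabilizers, has a rational point if it has points at all real places. Over a $p$-adic field such a space always has a point [Bo, §7].

**(c)** Odlyzko's bound [Od] gives $D\gg60^d$. Hence, for fixed $s>0$ and $0<A<60^s$, we have $A^dD^{-s}\ll D^{-\eta}$ for some $\eta>0$.

### 2.2 The spaces

A **test space** is one of the following homogeneous spaces $Z$ of $\bar{\mathbf G}$. Each has a rational point $z$, whose stabilizer $H\subset\mathbf G$ is semisimple and simply connected.

**Family I: $B_2=C_2$, $G_2$, $B_4$.** The group $\bar{\mathbf G}$ acts on a totally positive definite quadratic space $(V,f)$ of dimension $N=5,7,9$ respectively. It is either $\mathrm{SO}(V)$ or the automorphism group of an octonion algebra with trace-zero part $V$. For any totally positive $m\in k$, take $Z=Z_m=\{f=m\}$. It has a rational point by Hasse–Minkowski.

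**Family II: $C_n$ ($n\ge3$), $F_4$.** In type $C_n$, $\mathbf G$ is the unitary group of a hermitian form of rank $n$ over a quaternion algebra. Write the form as an orthogonal sum of forms of ranks $2$ and $n-2$, and let $H$ be the product of their unitary groups.

In type $F_4$, the Hasse principle shows that $\mathbf G$ is the automorphism group of the Jordan algebra of $3\times3$ hermitian matrices over the definite octonions. Let $H$ be the stabilizer of $\mathrm{diag}(1,0,0)$. In both cases put $Z=\mathbf G/H$.

**Family III: $B_n$ ($n\ge5$), $D_n$ ($n\ge6$), $E_7$, $E_8$.** Let $B$ be the totally definite quaternion algebra over $k$ that splits at every finite place other than possibly $v_0$. Let $Z$ be the variety of homomorphisms $\mathrm{SL}_1(B)\to\mathbf G$ that are geometrically conjugate to the embedding attached to the highest root $\theta$.

In these types $\theta$ is a fundamental weight. So the geometric stabilizer is the derived group of the Levi subgroup centralizing $\theta^\vee$, and it is simply connected. A compact simple group contains a long-root $\mathrm{SU}(2)$, so $Z(k)\neq\emptyset$ by (b).

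Recall that a pseudo-finite field has trivial Brauer group, and that every semisimple group over it is quasi-split.

**Lemma 2.1.** *In Families II and III, let $E$ be a pseudo-finite field containing $k$, or let $E=k_v$ with $v\ne v_0$ finite. Then $H$ is normalized by a maximal $E$-split torus $S$ of $\mathbf G$. If $E=k_v$, then $H$ is normalized by a maximal $k_v$-torus containing $S$ and a maximal $k_v^{\rm nr}$-split torus.*

*Proof.* In Family III, $B$ splits over $E$. Thus $H$ is the derived group of an $E$-Levi subgroup, and that Levi subgroup contains the centralizer of a maximal split torus.

In Family II, $H$ and $\mathbf G$ have the same absolute rank. They also have the same $E$-rank. Indeed both are split, except in type $C_n$ over a local division algebra. There hermitian forms are classified by rank, and both $E$-ranks equal $\lfloor n/2\rfloor$. Moreover $H$ splits over $k_v^{\rm nr}$.

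The last assertion follows by taking a special torus of Bruhat–Tits [Ti, 1.10] in the Levi subgroup, respectively in $H$, and passing to its centralizer. ∎

For a cocharacter $\lambda$ of $H$, let $\rho_H(\lambda)$ and $\rho_G(\lambda)$ be half the sums of its positive weights on $\mathfrak h=\operatorname{Lie}H$ and $\mathfrak g=\operatorname{Lie}\mathbf G$.

**Table 1.** Here $\theta^\vee$ and the standard coweights $e_i$ refer to the first factor of $H$. In type $C_n$, the coweights $e_3,e_4$ belong to the second factor.

| Type | $H$ over $\bar k$ | $\lambda$ | $\beta=\rho_H(\lambda)/\rho_G(\lambda)$ |
|---|---|---|---|
| $B_2$ | $\mathrm{Spin}_4$ | $2e_1$ | $2/3$ |
| $G_2$ | $\mathrm{SL}_3$ | $\theta^\vee$ | $2/3$ |
| $B_4$ | $\mathrm{Spin}_8$ | $2e_1$ | $6/7$ |
| $C_n$, split over $F$ | $\mathrm{Sp}_4\times\mathrm{Sp}_{2n-4}$ | $e_1+e_3$ | $n/(2n-1)$ |
| $C_n$, not split over $F$ | $\mathrm{Sp}_4\times\mathrm{Sp}_{2n-4}$ | $e_1+e_2+e_3+e_4$ | $(n-1)/(2n-3)$ |
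| $F_4$ | $\mathrm{Spin}_9$ | $\theta^\vee$ | $3/4$ |
| $B_n$, $n\ge5$ | $\mathrm{Spin}_{2n-3}\times\mathrm{SL}_2$ | $2e_1$ | $(2n-5)/(2n-1)$ |
| $D_n$, $n\ge6$ | $\mathrm{Spin}_{2n-4}\times\mathrm{SL}_2$ | $\theta^\vee$ | $(2n-7)/(2n-3)$ |
| $E_7$ | $\mathrm{Spin}_{12}$ | $\theta^\vee$ | $9/17$ |
| $E_8$ | $E_7$ | $\theta^\vee$ | $17/29$ |

The rows with $\theta^\vee$ use $\rho(\theta^\vee)=h^\vee-1$, where $h^\vee$ is the dual Coxeter number. In every row $\beta>\frac12$.

**Lemma 2.2.** *The cocharacter $\lambda$ can be chosen to be defined over $F$.*

*Proof.* For $2e_1$ we need the quadratic form of the spin factor to be isotropic over $F$. This is automatic in dimension at least $5$. In type $B_2$ it holds because $V_F$ has Witt index $2$.

In type $G_2$, $H_F$ is $\mathrm{SL}_3$ or a quasi-split $\mathrm{SU}_3$. In type $C_n$, either $H_F$ is split, or $n\ge4$ by the rank hypothesis and both hermitian forms are isotropic.

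In the remaining cases the first factor has type $B_4$, $D_r$ ($r\ge4$) or $E_7$. As in Family III, fact (b) shows that it contains a split long-root $\mathrm{SL}_2$ over $F$. ∎

### 2.3 The main arithmetic statement

By finiteness of local Galois cohomology, the groups $H_F$ that occur, over all $\Gamma,Z,z$, form finitely many $G$-conjugacy classes. Fix representatives. Geometrically conjugate $F$-cocharacters are $G$-conjugate, so we may assume that all representatives contain the same $\lambda$. Let $a\in G$ be the image of $\lambda(\varpi)$.

*Whenever $z$ has been chosen, we change the identification at $v_0$ by an inner automorphism so that $H_F$ is one of these representatives.* This replaces $\Gamma$ by a conjugate.

Give the adelic points of $Z$ the Tamagawa measure $D^{-\dim Z/2}\prod_v|\omega|_v$, where $\omega$ is an invariant volume form over $k$. If $\Omega\subset Z(\mathbb A')$ is compact, open, $\Gamma$-invariant and contains $z$, put
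$$\delta(z,\Omega)=\operatorname{vol}\big(\mathbf G(k_\infty)z\times\tilde Kz\times\Omega\big).$$
Let $\delta(\Gamma)$ be the infimum over all $Z,z,\Omega$.

**Theorem D.** *For every $\epsilon>0$, only finitely many conjugacy classes of lattices have $\delta(\Gamma)\ge\epsilon$.*

Let $\Sigma(\Gamma)$ be the finite set of finite places $v\ne v_0$ at which $\Gamma$ fixes no hyperspecial point of the building. Let $q(\Gamma)$ be the largest residue cardinality $q_v$ with $v\in\Sigma(\Gamma)$, or $1$ if this set is empty. The first half of the proof of Theorem D is the following estimate, proved in Sections 4 and 5.

**Proposition 2.3.** *There is $\eta>0$ such that $\delta(\Gamma)\ll D^{-\eta}\,q(\Gamma)^{-1/10}$.*

## 3. Theorem D implies Theorem B

Let $\mu$ be the invariant probability measure on $\Gamma\backslash G$. Given $z$, put $Y=\Gamma\backslash\Gamma H(F)K$, where we also write $H(F)$ for its image in $G$.

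**Lemma 3.1.** $\mu(Y)\ll\delta(z,\Omega)$.

*Proof.* For $g\in\mathbf G(\mathbb A)$ let
$$r(g)=\#\{y\in\mathbf G(k)z:\ g^{-1}y\in\mathbf G(k_\infty)z\times\tilde Kz\times\Omega\}.$$
Unfold the sum as in Siegel's mean value theorem. Since $\mathbf G$ and $H$ have Tamagawa number $1$, the mean of $r$ over $\mathbf G(k)\backslash\mathbf G(\mathbb A)$ is at most $\delta(z,\Omega)$.

Let $U\subset\mathbf G(\mathbb A')$ be a compact open subgroup preserving $\Omega$. Let $\Lambda$ be a finite-index subgroup of $\mathbf G(k)\cap U$ that maps into $\Gamma$. By strong approximation, the mean above is also the mean of $r$ over $\Lambda\backslash\mathbf G(F)$.

Let $\gamma\in\Gamma$. The compact group $\bar{\mathbf G}(k_\infty)$ is connected, so $\gamma z\in\mathbf G(k_\infty)z$. The Hasse principle for $H$ then gives $\gamma z\in\mathbf G(k)z$. Also $\gamma z\in\Omega$. Hence $r(g)\ge1$ whenever $g\in\mathbf G(F)$ maps into $\Gamma H(F)(K\cap G^+)$.

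The probability measure on $\Lambda\backslash\mathbf G(F)$ pushes forward to the normalized restriction of $\mu$ to $\Gamma\backslash\Gamma G^+$. So $\Gamma\backslash\Gamma H(F)(K\cap G^+)$ has measure at most $\delta(z,\Omega)$. At most $[G:G^+]$ right translates of this set cover $Y$. ∎

**Lemma 3.2.** *There is $c>0$ such that, for all $j\ge1$,*
$$\nu_{a^j}(\Gamma)\ge2c\,(\deg a^j)^{\beta-1}-[G:G^+]\,\mu(Y).$$

*Proof.* Put $K_H=K\cap H(F)$ and $c_j=|K_Ha^jK/K|/\deg a^j$. The standard estimates for double cosets give
$$\deg a^j\asymp q^{2j\rho_G(\lambda)},\qquad|K_Ha^jK/K|=[K_H:K_H\cap a^jK_Ha^{-j}]\asymp q^{2j\rho_H(\lambda)}.$$
There are finitely many possibilities for $H_F$. Hence $c_j\ge2c(\deg a^j)^{\beta-1}$ for a fixed $c>0$.

Let $\varphi$ be the indicator function of $Y$. If $x\in\Gamma H(F)$, then $xK_Ha^j\subset\Gamma H(F)$, so $T_{a^j}\varphi(x)\ge c_j$. By right $K$-invariance, $T_{a^j}\varphi\ge c_j\varphi$ everywhere.

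There are at most $[G:G^+]$ characters of $G$. Each one occurring in $L^2(\Gamma\backslash G)$ has inner product at most $\mu(Y)$ with $\varphi$ in absolute value. Therefore
$$c_j\,\mu(Y)\le\langle T_{a^j}\varphi,\varphi\rangle\le[G:G^+]\,\mu(Y)^2+\nu_{a^j}(\Gamma)\,\mu(Y).$$
Divide by $\mu(Y)>0$. ∎

For fixed $j$, Theorem D and Lemma 3.1 make the error term smaller than $c(\deg a^j)^{\beta-1}$ for all but finitely many classes. This gives Theorem B.

## 4. Proposition 2.3 for Family I

Write $N=2n+1$ and $b(x,y)=f(x+y)-f(x)-f(y)$. Let $\Delta$ be half the determinant of $b$ in a $k$-basis of $V$. It is totally positive.

### 4.1 Invariant lattices

Let $v\ne v_0$ be finite and let $L\subset V_v$ be a lattice. Let $\alpha$ generate the ideal generated by $f(L)$. Define:

- $r(L)$, the codimension of the radical of the quadratic form $f/\alpha$ on $L/\mathfrak p_vL$, where the radical consists of the zeros of the form that are orthogonal to everything;
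- $e(L)$, the valuation of the half-determinant of $(L,f/\alpha)$.

Then $e(L)\ge N-r(L)$. This also holds in residue characteristic $2$. Indeed, the half-determinant is an integral polynomial in the coefficients of the form, and each of its monomials has at least $N-r(L)$ factors involving basis vectors of the radical. If $r(L)=N$, the stabilizer of $L$ in $\mathrm{SO}(V_v)$ is hyperspecial.

**Lemma 4.1.** *There is a $\Gamma$-stable lattice $L_v$ with $r(L_v)\ge n+1$. If $v\in\Sigma(\Gamma)$, we can also require $r(L_v)<N$.*

*Proof.* Let $L$ be maximal among $\Gamma$-stable lattices on which $f$ is integral. Let $L'\subset L$ be the preimage of the radical of $f$ modulo $\mathfrak p_v$. Then $f/\varpi_v$ is integral on $L'$. Let $L''\subset L'$ be the preimage of the radical of its reduction.

We have $\varpi_vL\subset L''$, and $f$ is integral on $\varpi_v^{-1}L''$. By maximality $L''=\varpi_vL$. Hence $\dim L/L'+\dim L'/L''=N$, and one of $L,L'$ has $r\ge n+1$.

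For $\mathrm{SO}(V)$ the second assertion is automatic. In type $G_2$, the group $\Gamma$ fixes a non-hyperspecial vertex $x$. We may assume that the weights $\chi$ of $V$ take at $x$ the values
$$0,\pm\tfrac13,\pm\tfrac13,\pm\tfrac23\qquad\text{or}\qquad0,0,0,\pm\tfrac12,\pm\tfrac12.$$
In a Chevalley weight basis, the stabilizer of $x$ preserves $\bigoplus_\chi\mathfrak p_v^{\lceil s-\chi(x)\rceil}e_\chi$ for every real $s$. Taking $s=\frac13$ in the first case gives $r=6$. Taking $s=\frac12$ in the second gives $r=4$. ∎

Choose such lattices, equal for almost all $v$ to the completions of one global lattice. Write $\alpha_v,r_v,e_v$ for their invariants. Let $\mathfrak a$ be the fractional ideal of $\mathcal O_k[1/v_0]$ with local generators $\alpha_v$, and put $\mathfrak d=\prod_{v\ne v_0}\mathfrak p_v^{e_v}$.

For a totally positive $m\in\mathfrak a$ put
$$\Omega_v=\{x\in L_v:\ f(x)=m,\ b(x,L_v)=\alpha_v\mathcal O_v\},\qquad\Omega=\prod_{v\ne v_0}\Omega_v.$$
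Since $r_v\ge3$, the reduction of $f/\alpha_v$ contains a hyperbolic plane. So $\Omega_v\ne\emptyset$ by Hensel's lemma. Thus $\Omega$ is a nonempty $\Gamma$-invariant compact open subset of $Z_m(\mathbb A')$. By (a) and Lang's theorem, $\mathbf G(\mathbb A')$ is transitive on $Z_m(\mathbb A')$. Strong approximation therefore gives a rational point $z\in\Omega$.

### 4.2 The volume

Take $\omega=dx_1\cdots dx_N/df$. At a real place the sphere has volume $c_N|m|_v^{n-1/2}|\Delta|_v^{-1/2}$, where $c_N=2^n\pi^{N/2}/\Gamma(N/2)$. Explicitly,
$$c_5=\frac{16\pi^2}3,\qquad c_7=\frac{64\pi^3}{15},\qquad c_9=\frac{256\pi^4}{105}.$$
At $v_0$ the volume of $\tilde Kz$ is $\asymp|m|_{v_0}^{n-1/2}|\Delta|_{v_0}^{-1/2}$. This is because the data $(V_F,f/m,z,\tilde K)$ fall into finitely many isomorphism classes.

At any other finite place, $\Omega_v$ has volume $\sigma_v|\alpha_v|_v^{n-1/2}|\Delta|_v^{-1/2}$. Here $q_v^{r_v-1}\sigma_v$ is the number of smooth points of the reduced equation in the nondegenerate $r_v$-dimensional quotient.

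Let $X$ be the norm of the ideal $m\mathfrak a^{-1}$ of $\mathcal O_k[1/v_0]$. The product formula gives
$$\delta(z,\Omega)\asymp c_N^d\,D^{-n}\,X^{n-1/2}\,\mathrm N(\mathfrak d)^{-1/2}\prod_{v\ne v_0}\sigma_v.\tag{2}$$

Counting points on quadrics over finite fields gives, with $r=r_v$,
$$\sigma_v\le\begin{cases}1&r\text{ odd},\ q_v\text{ even},\\1+q_v^{-(r-1)/2}&r\text{ odd},\ q_v\text{ odd},\\\max\{1+q_v^{-r/2},\ (1+q_v^{1-r/2})(1-q_v^{-r/2})\}&r\text{ even}.\end{cases}$$
It follows that
$$\sigma_v\,q_v^{-e_v/10}\le1+q_v^{-n}.\tag{3}$$
This is immediate if $r=N$. If $r<N$ and $q_v\ge7$, the left side is at most $(1+q_v^{-1})q_v^{-1/10}<1$. For $q_v\le5$, substitute the values $n+1\le r<N$ and use $e_v\ge N-r$.

For $v\in\Sigma(\Gamma)$, the left side of (3) is also at most $2q_v^{-1/10}$.

### 4.3 Two choices of $m$

*First choice.* Comparing determinants gives $(\Delta)=\mathfrak a\mathfrak d\mathfrak b^2$ for a fractional ideal $\mathfrak b$, because $N$ is odd. Replace each $L_v$ by $\mathfrak bL_v$. This changes $\mathfrak a$ to $\mathfrak a\mathfrak b^2$ and does not change $r_v$ or $e_v$. Now $m=\Delta$ gives $X=\mathrm N(\mathfrak d)$.

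*Second choice.* Regard $\mathfrak a$ as a fractional ideal of $\mathcal O_k$ prime to $v_0$. In the quaternion algebra $B$ of §2.2, take a fractional left ideal of a maximal order with reduced norm $\mathfrak a$. With the form $\operatorname{Tr}_{k/\mathbb Q}\circ\operatorname{nrd}$, it is a Euclidean lattice of rank $4d$. Its Gram determinant is at most $2^{-4d}D^4\mathrm N(\mathfrak a)^4q^2$.

By Minkowski's theorem it has a nonzero element whose reduced norm $m\in\mathfrak a$ satisfies
$$\operatorname{Tr}m\le\frac2\pi\,((2d)!)^{1/(2d)}\big(D\,\mathrm N(\mathfrak a)\sqrt q\big)^{1/d}.$$
This $m$ is totally positive, so $\mathrm N(m)\le(\operatorname{Tr}m/d)^d$. By Stirling's formula and $4/(\pi e)<0.47$, we get $X\ll0.47^dD$.

Take the better of the two choices. Then
$$X^{n-1/2}\ll\mathrm N(\mathfrak d)^{2/5}\,(0.47^dD)^{n-9/10}.$$
We have $\prod_v(1+q_v^{-n})\le(\zeta(n)/\zeta(2n))^d$. So (2) and (3) give
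$$\delta(\Gamma)\ll\Big(c_N\cdot0.47^{\,n-9/10}\,\frac{\zeta(n)}{\zeta(2n)}\Big)^dD^{-9/10}\,q(\Gamma)^{-1/10}.$$
For $N=5,7,9$ the constant in parentheses is less than $35,33,25$ respectively. Since $60^{9/10}>39$, fact (c) proves Proposition 2.3 for Family I. ∎

## 5. Proposition 2.3 for Families II and III

Write $\dim Z=2w+t$, where $t\in\{0,1\}$ is the difference of the absolute ranks of $\mathbf G$ and $H$. Let $\kappa\in\{1,2,4\}$ be the order of the centre $C$ of $\mathbf G$. Let $R=\prod m_i!/\prod m_i'!$, where $m_i$ and $m_i'$ are the exponents of $\mathbf G$ and $H$.

| Type | $w$ | $R$ |
|---|---|---|
| $C_n$ | $4n-8$ | $(2n-1)!\,(2n-3)!/6$ |
| $F_4$ | $8$ | $11!/6$ |
| $B_n$ | $4n-5$ | $(2n-1)!\,(2n-3)!$ |
| $D_n$ | $4n-7$ | $(2n-3)!\,(2n-5)!\,(n-1)(n-2)$ |
| $E_7$ | $33$ | $17!\,13!\,11!/(5!\,3!)$ |
| $E_8$ | $57$ | $29!\,23!\,19!/(9!\,5!)$ |

In all cases $w\ge4$, and $w\ge17$ if $\kappa=4$. Also $R\ge2\lceil w/2\rceil!$, so
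$$R\ge2\max(1,w/44)^{w/2}.\tag{4}$$

The orthogonal complement $\mathfrak h^\perp$ for the Killing form generates $\mathfrak g$, because the subalgebra it generates is a nonzero ideal. We use this here and in Section 6.

### 5.1 Choice of $z$ and $\Omega$

For each finite $v\ne v_0$ choose a point $x_v$ of the building fixed by $\Gamma$, hyperspecial if $v\notin\Sigma(\Gamma)$. Let $P_v\subset\mathbf G(k_v)$ and $\bar P_v\subset\bar{\mathbf G}(k_v)$ be its stabilizers. For almost all $v$, take $x_v$ to come from an integral model in which $\mathbf G$ and $H$ are both reductive.

By strong approximation we can replace $z$ by a $\mathbf G(k)$-translate with the following effect. At each of the finitely many other places, $x_v$ lies in the apartment of a torus $S$ as in Lemma 2.1. At the remaining places, $z$ moves only by an element of $P_v$.

Now $H$ is generated by root subgroups for the torus of Lemma 2.1. So $x_v$ determines a parahoric subgroup $P_v'\subset P_v$ of $H(k_v)$. Let $M_v'$ and $M_v$ be the reductive quotients over the residue field. Then $M_v'$ is a connected reductive subgroup of $M_v$ of corank $t$, and its roots are the roots of $M_v$ that belong to $H$.

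Put $\Omega=\prod_{v\ne v_0}\bar P_vz$. It is $\Gamma$-invariant.

If $x_v$ is hyperspecial, then $\bar P_vz=P_vz$. Indeed, by Lang's theorem and Hensel's lemma, both are the set of integral points of the quotient of the two reductive group schemes. If $v\in\Sigma(\Gamma)$, then $\bar P_vz$ is a union of at most
$$|H^1(k_v,C)|\le\kappa^2/|\kappa|_v\tag{5}$$
translates of $P_vz$. The bound (5) follows from Tate's local duality and Euler characteristic formula.

### 5.2 Prasad's formula

By [Pr, Theorem 3.7], the Tamagawa volume of $\mathbf G(k_\infty)$ times a coherent product of parahoric subgroups is the reciprocal of
$$D^{\dim\mathbf G/2}\,\mathrm N(\mathfrak d_{k'/k})^{s/2}\Big(\prod_i\frac{m_i!}{(2\pi)^{m_i+1}}\Big)^d\prod_v\mathsf e(P_v),\qquad\mathsf e(P_v)=\frac{q_v^{(\dim M_v+\dim\mathcal M_v)/2}}{|M_v(\mathbb F_{q_v})|}.$$
Here $k'$ is the splitting field of the quasi-split inner form, with relative discriminant $\mathfrak d_{k'/k}$. The group $\mathcal M_v$ is the reductive quotient of a special parahoric subgroup of that form, hyperspecial if possible. In our cases $k'=k$ except in outer type $D_n$, where $s=2n-1$.

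Apply this formula to $\mathbf G$ and to the simple factors of $H$. In outer type $D_n$, the factor of type $D_{n-2}$ has the same field $k'$ and has $s=2n-5$. The place $v_0$ contributes a bounded factor. With $\xi_v=\mathsf e(P_v')/\mathsf e(P_v)$, and using (5), we get
$$\delta(z,\Omega)\ll D^{-w-t/2}\,\mathrm N(\mathfrak d_{k'/k})^{-2}\Big(\frac{\kappa(2\pi)^{w+t}}R\Big)^d\prod_{v\notin\Sigma(\Gamma)}\xi_v\prod_{v\in\Sigma(\Gamma)}\kappa^2\xi_v.\tag{6}$$

Write $\dim\mathcal M_v-\dim\mathcal M_v'=2w_v+t$ and $\dim M_v-\dim M_v'=2w_v'+t$. Then
$$\xi_v=q_v^{-(w_v+w_v'+t)}\,\frac{|M_v(\mathbb F_{q_v})|}{|M_v'(\mathbb F_{q_v})|}.$$

*Places outside $\Sigma(\Gamma)$.* Here $w_v=w_v'=w$ and both groups are semisimple. The group $M_v'$ has at most two simple factors, and the $i$-th degree of each is at least $i+1$. The order formulas give $\xi_v\le\prod_{j\ge2}(1-q_v^{-j})^{-2}$. So the product over these places is at most $\prod_{j\ge2}\zeta(j)^{2d}<5.3^d$.

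*Places in $\Sigma(\Gamma)$.* The order polynomial of $M_v'$ divides that of $M_v$, by Lagrange's theorem applied over infinitely many extension fields. The quotient is monic. It has the root $0$ with multiplicity $w_v'$, and its other $w_v'+t$ roots are roots of unity. Hence
$$\xi_v\le q_v^{-(w_v-w_v')}(1+q_v^{-1})^{w_v'+t}.$$

Suppose that $\mathbf G$ splits over $k_v^{\rm nr}$. Then $w_v=w$, and we claim $w_v'\le w-1$. Otherwise every root outside $H$ takes an integer value at $x_v$. These roots generate the root lattice, because $\mathfrak h^\perp$ generates $\mathfrak g$. Then $x_v$ would be hyperspecial, a contradiction.

If $\mathbf G$ does not split over $k_v^{\rm nr}$, then it has type $D_n$ and $v$ ramifies in $k'$. The relative root systems over $k_v^{\rm nr}$ are $B_{n-1}\supset B_{n-3}\times A_1$. So $w_v'\le w_v=w-2$, and the relative discriminant in (6) supplies a factor at most $q_v^{-2}$.

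In both cases the total contribution of $v$ is at most $\phi(q_v)$, where
$$\phi(x)=\kappa^2(1+1/x)^w/x.$$

### 5.3 The numerical estimate

The function $\phi$ is decreasing, and at most $d$ places lie over each prime $\ell$. Hence
$$\prod_{v\in\Sigma(\Gamma)}\phi(q_v)\ll q(\Gamma)^{-1}\prod_\ell\max(1,\phi(\ell))^d.$$
Since $16e<44$, we have $\phi(\ell)<1$ for $\ell\ge\max(w,44)$. Also $\prod_{\ell<44}(1+1/\ell)<4.4$. If $w>44$, comparison with the sum over odd integers gives $\sum_{44<\ell<w}1/\ell\le\frac12\log(w/44)$. Therefore
$$\prod_\ell\max(1,\phi(\ell))\le b_\kappa\cdot4.4^w\max(1,w/44)^{w/2},\qquad b_\kappa=\prod_\ell\max(1,\kappa^2/\ell).$$
Here $b_1=1$, $b_2=8/3$ and $b_4<559$.

Combining this with (4) and (6) gives
$$\delta(\Gamma)\ll A^dD^{-w-t/2}q(\Gamma)^{-1},\qquad A=2.65\,\kappa b_\kappa\cdot4.4^w(2\pi)^{w+t}.$$
Since $2\pi<\sqrt{60}$, we have $A/60^{w+t/2}\le2.65\,\kappa b_\kappa\cdot0.461^w$. This is less than $0.64$ if $\kappa\le2$ and $w\ge4$. It is less than $0.02$ if $\kappa=4$ and $w\ge17$. Fact (c) completes the proof of Proposition 2.3. ∎

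## 6. Proof of Theorem D

**Corollary 6.1.** *Up to conjugacy, the lattices with $\delta(\Gamma)\ge\epsilon$ are subgroups of finitely many lattices $\Gamma_0$. Each $\Gamma_0$ is the stabilizer in $\bar{\mathbf G}(k)$ of a coherent family of points $(x_v)_{v\ne v_0}$.*

*Proof.* By Proposition 2.3, $D$ and $q(\Gamma)$ are bounded. By Hermite's theorem there are finitely many pairs $(k,v_0)$. For each pair, $\mathbf G$ is unramified outside a fixed finite set of places. The Hasse principle for adjoint groups then leaves finitely many $\mathbf G$.

The lattice $\Gamma$ fixes a coherent family $(x_v)$ of barycentres of facets, hyperspecial outside that finite set. The group $\bar{\mathbf G}(k_v)$ is transitive on hyperspecial points [Ti, 2.5]. So these families form finitely many $\bar{\mathbf G}(\mathbb A')$-orbits. By finiteness of class numbers they form finitely many $\bar{\mathbf G}(k)$-orbits. Finally, there are only finitely many identifications at $v_0$, up to conjugacy. ∎

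It remains to treat the subgroups of one $\Gamma_0$. The next lemma says that no proper algebraic subgroup has dense orbits through all points of all test spaces.

Let $E$ be $\mathbb Q_\ell$, or an ultraproduct of characteristic zero of prime fields $\mathbb F_\ell$. Let $E_1,\dots,E_s$ be the field factors of $k\otimes E$, omitting $k_{v_0}$ when $E=\mathbb Q_p$. In the ultraproduct case these fields are pseudo-finite. Put $\mathbf R=\prod_i\operatorname{Res}_{E_i/E}\mathbf G$.

**Lemma 6.2.** *For every proper algebraic $E$-subgroup $\mathbf N\subset\mathbf R$, there are a test space $Z$ and a point $y\in\prod_iZ(E_i)$ such that $\mathbf Ny$ is not Zariski dense in $\prod_i\operatorname{Res}_{E_i/E}Z$.*

*Proof. Case 1: $\mathbf N^\circ$ is reductive.* Take any $Z$ and $y$, and work over $\bar E$. We use two theorems.

- By Luna [Lu], a dense double coset of two reductive subgroups of a connected reductive group is the whole group.
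- By Onishchik [On] (see also [Ak, §4]), a simple group is a product of two proper connected reductive subgroups only in types $A_{2n-1}$, $B_3$ and $D_n$. In type $D_n$ with $n\ge5$, one factor is $\mathrm{Spin}_{2n-1}$, so the other is transitive on the unit sphere.

In type $D_n$ our $H$ is not $\mathrm{Spin}_{2n-1}$. It is not transitive on the sphere either, since it preserves a nondegenerate $4$-dimensional subspace. Thus $H$ is never a factor in such a factorization of $\mathbf G$.

Suppose that $\mathbf Ny$ is dense. By Luna's theorem, $\mathbf N$, and hence $\mathbf N^\circ$, is transitive on a product of copies of $\mathbf G/H$. By the previous paragraph, $\mathbf N^\circ$ projects onto every simple factor of $\mathbf R$. Since it is proper, the projection of its Lie algebra to some pair of factors is the graph of an isomorphism. Transitivity on these two factors gives $\mathbf G=H\cdot H'$ with $H'\cong H$. This is again excluded.

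*Case 2: $\mathbf N^\circ$ is not reductive.* By Borel–Tits [BT], $\mathbf N$ lies in a proper parabolic $E$-subgroup. So it suffices to treat a proper parabolic $E_i$-subgroup $\mathbf P\subset\mathbf G$, and to find $y\in Z(E_i)$ with $\mathbf Py$ not dense.

In Families II and III, Lemma 2.1 gives $y$ whose stabilizer $H$ is normalized by a maximal split torus $S\subset\mathbf P$. The algebra $\operatorname{Lie}\mathbf P$ is the sum of the nonnegative weight spaces of a nontrivial cocharacter of $S$. This cocharacter acts nontrivially on $\mathfrak h^\perp$, since $\mathfrak h^\perp$ generates $\mathfrak g$. As $\mathfrak h^\perp$ is self-dual, it contains a nonzero vector of positive weight. That vector is orthogonal to $\operatorname{Lie}\mathbf P+\mathfrak h$. So this sum is not $\mathfrak g$, and $\mathbf Py$ is not dense.

In Family I, $\mathbf P$ stabilizes a nonzero totally isotropic subspace $W\subset V_{E_i}$, of dimension at most $2$ in type $G_2$. The proper closed subset $Z_m\cap W^\perp$ is $\mathbf P$-stable. It has an $E_i$-point if $W^\perp/W$ represents $m$. We choose $m$ as follows.

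- If $E_i=k_v$, choose a totally positive $m\in k$ in a local square class represented by $W^\perp/W$.
- If $E_i$ is pseudo-finite, take $m=\Delta$. When $\dim W^\perp/W\ge3$, this space is isotropic and represents everything. Otherwise $\dim W=n\in\{2,4\}$, and $W^\perp/W\cong\langle(-1)^n\Delta\rangle=\langle\Delta\rangle$. ∎

**Proposition 6.3.** *If $\Gamma_1,\Gamma_2,\dots$ are distinct finite-index subgroups of $\Gamma_0$, then $\liminf\delta(\Gamma_i)=0$.*

*Proof.* Constants may now depend on $\Gamma_0$ and on the sequence, but not on $i$. The indices tend to infinity because $\Gamma_0$ is finitely generated.

Let $P=\prod_{v\ne v_0}P_v$ be the stabilizer of $(x_v)$ in $\mathbf G(\mathbb A')$. Write $P=\prod_\ell P_\ell$, grouping the places by residue characteristic. Let $U_i\subset P$ be the closure of the preimage of $\Gamma_i$ in $\mathbf G(k)$. It is open.

For the types $B_n$, $C_n$ ($n\ge2$), $D_n$ ($n\ge5$), $E_7$, $E_8$, $F_4$ and $G_2$, the $\{v_0\}$-congruence kernel is central when the rank at $v_0$ is at least $2$ [PR, Theorem 9.24]. It is therefore finite [PrR, Theorem 2]. Hence $[P:U_i]\to\infty$.

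It suffices to find, along a subsequence, one test space $Z$ and points $y_i\in Z(\mathbb A')$ with
$$\operatorname{vol}(U_iy_i)\to0.\tag{7}$$
Indeed, the open set $U_iy_i$ contains a point $z_i\in\mathbf G(k)z$ by strong approximation. The set $\Omega_i=\Gamma_iU_iy_i$ is a union of boundedly many translates of $U_iy_i$, because the image of $\mathbf G(k)\cap P$ has finite index in $\Gamma_0$. The volume factors at $\infty$ and $v_0$ do not depend on $i$. So (7) gives $\delta(z_i,\Omega_i)\to0$.

*Case 1: along a subsequence there are primes $\ell_i\to\infty$ such that the image $\bar U_i$ of $U_i$ in $\mathbf G(\mathcal O_k/\ell_i)$ is proper.*

Apply Nori's theorem [No] (see also [Br, §2]) to the simply connected group $\operatorname{Res}_{k/\mathbb Q}\mathbf G$. It shows that $\bar U_i$ lies in a proper algebraic $\mathbb F_{\ell_i}$-subgroup defined by equations of bounded degree. Take a nonprincipal ultraproduct of these equations. We obtain a proper algebraic subgroup $\mathbf N\subset\mathbf R$ over the ultraproduct $E$ of the fields $\mathbb F_{\ell_i}$.

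Lemma 6.2 gives $Z$, a point $y$, and a nonzero regular function vanishing on $\mathbf Ny$. Represent $y$ by points $\bar y_i\in Z(\mathcal O_k/\ell_i)$. By Łoś's theorem, for infinitely many $i$ the orbit $\bar U_i\bar y_i$ lies in a proper hypersurface section of bounded degree. The Lang–Weil estimates give
$$|\bar U_i\bar y_i|\,/\,|Z(\mathcal O_k/\ell_i)|\ll\ell_i^{-1}.$$
By Lang's theorem and Hensel's lemma, $\bar y_i$ lifts to some $y_i\in Pz$. Then $\operatorname{vol}(U_iy_i)\ll\ell_i^{-1}\operatorname{vol}(Pz)$, which proves (7).

*Case 2: there is $\ell_0$ such that every $U_i$ surjects onto $\mathbf G(\mathcal O_k/\ell)$ for all $\ell>\ell_0$.*

For large $\ell$, the kernel of $P_\ell\to\mathbf G(\mathcal O_k/\ell)$ lies in the Frattini subgroup (see [MVW]). So, after enlarging $\ell_0$, each $U_i$ surjects onto $P_\ell$ for $\ell>\ell_0$.

For $\ell$ larger than some $\ell_1\ge\ell_0$, the simple quotients of $P_\ell$ are groups of Lie type in characteristic $\ell$. They are not composition factors of $P_{\ell'}$ for $\ell_0<\ell'\ne\ell$. Nor are they composition factors of closed subgroups of $P_{\ell'}$ for $\ell'\le\ell_0$, since their orders are divisible by $\ell$. Goursat's lemma gives $U_i\supset\prod_{\ell>\ell_1}P_\ell$ for all $i$.

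The group $\prod_{\ell\le\ell_1}P_\ell$ has an open subgroup that is a product of pro-$\ell$ groups for distinct $\ell$. Every closed subgroup of such a product is itself a product. Hence, for one prime $\ell$ and along a subsequence, the projections $W_i$ of $U_i$ to $P_\ell$ have index tending to infinity. We may assume that they converge in the Hausdorff metric to a closed subgroup $W$.

The group $W$ is not open. Otherwise it contains an open normal pro-$\ell$ subgroup $J$ of $P_\ell$, whose Frattini subgroup $\Phi(J)$ is open. For large $i$ we would have $(W_i\cap J)\Phi(J)=J$, and so $W_i\supset J$, which bounds the index.

Thus $\operatorname{Lie}W$ is a proper subalgebra of $\operatorname{Lie}\mathbf R$, with $E=\mathbb Q_\ell$. An open subgroup of $W$ lies in a proper algebraic subgroup $\mathbf N$: take the normalizer of $\operatorname{Lie}W$, or the corresponding normal subgroup if $\operatorname{Lie}W$ is an ideal.

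Lemma 6.2 gives $Z$ and $y$ such that the compact set $Wy$ has measure zero. The sets $W_iy$ eventually lie in any given neighbourhood of $Wy$, so their measures tend to zero. Complete $y$ to an adelic point by using a rational point at all other places. This proves (7). ∎

If Theorem D failed, Corollary 6.1 would give infinitely many subgroups of one $\Gamma_0$ with $\delta\ge\epsilon$. This contradicts Proposition 6.3. **Theorems D, B and A are proved.** ∎

**Remark 6.4.** Sections 3 and 4 and Corollary 6.1 also apply in type $B_3$, with $N=7$, $H=\mathrm{Spin}_6$ and $\beta=4/5$. So Ramanujan lattices of type $B_3$ lie in finitely many commensurability classes, up to conjugacy. Lemma 6.2 fails there because $\mathrm{Spin}_7=G_2\cdot\mathrm{Spin}_6$. In types $D_4$, $D_5$ and $E_6$ we do not have a suitable test space for every global form.

## 7. Proof of Theorem C

Identify $\mathrm{PGSp}_4(F)$ with $\mathrm{SO}(f_0)$, where $f_0=x_0^2+x_1x_2+x_3x_4$. The special vertices are the lattices $L=gL_0$ with $L_0=\mathcal O_F^5$. Let $K$ be the stabilizer of $L_0$. The space $L/\varpi L$ has $(q+1)(q^2+1)$ totally isotropic planes, and each isotropic line lies in $q+1$ of them.

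The operator $A_1$ sums over the special vertices $L'$ with $L/(L\cap L')\cong\mathbb F_q$. There is one for each isotropic line. We have $A_2=q^2+1+A'$, where $A'$ sums over those $L'$ with $L/(L\cap L')\cong\mathbb F_q^2$. There are $q$ of these for each totally isotropic plane. In both cases $L\cap L'$ is the preimage of the orthogonal complement of the line or plane. Expanding $\Pi$ gives
$$q^3\,\Pi(q^{-2})=A'-(q+1)A_1+(q+1)(q^2+1).\tag{8}$$

Let $x\in F^5$ be such that $f_0(x)$ has valuation $0$ or $1$. Put $\chi_x(L)=1$ if $x\in L$, and $\chi_x(L)=0$ otherwise. We claim that the operator (8) annihilates $\chi_x$.

- Suppose $x\in L$. Let $s_1$ and $s_2$ be the numbers of isotropic lines and totally isotropic planes orthogonal to $x$ modulo $\varpi$. Then $A_1\chi_x(L)=s_1$ and $A'\chi_x(L)=qs_2$. Each plane contains either $1$ or $q+1$ lines orthogonal to $x$. Counting incidences gives $(q+1)s_1=(q+1)(q^2+1)+qs_2$, as required.
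- Suppose $x\in\varpi^{-1}L\setminus L$. Then $\varpi x$ reduces to a nonzero isotropic vector, and $A_1\chi_x(L)=1$. For each of the $q+1$ planes through this vector, exactly one of the $q$ lattices contains $x$. So $A'\chi_x(L)=q+1$, as required.
- If $x\notin\varpi^{-1}L$, all three terms vanish.

Now take $(z,\Omega)$ for $\Gamma$. For each of the finitely many representatives $H_F$, fix a vector $x$ on its fixed line, scaled as above. Then $z$ is a multiple of $x$. The set $\Gamma z\subset V(k)$ is bounded at every place other than $v_0$, so $\Gamma x$ meets each lattice in a finite set. Hence
$$\psi=\sum_{x'\in\Gamma x}\chi_{x'}$$
is a nonzero function on $\Gamma\backslash G/K$, and $\Pi(q^{-2})\psi=0$.

The compact set $L_0\cap Gx$ is a finite union of $K$-orbits, and $H(F)$ has finite index in the stabilizer of $x$ in $G$. So the support of $\psi$ is covered by boundedly many right translates of $Y$. By Lemma 3.1 and Theorem D, for all but finitely many classes we can choose $(z,\Omega)$ so that this support has measure less than $\frac12$.

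Only two characters of $G$ are trivial on $K$. A nonzero function on $\Gamma\backslash G$ in their span has support of measure at least $\frac12$. Thus the projection of $\psi$ orthogonal to the characters is nonzero, and it is annihilated by $\Pi(q^{-2})$. This gives a nontrivial zero at $u=q^{-2}$. ∎
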